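# On the endpoint multilinear restriction estimate for hypersurfaces of finite type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the endpoint case of the multilinear restriction conjecture of Bennett, Carbery and Tao for hypersurfaces of finite type in every dimension. The product of $d$ transversal extension operators maps $L^2\times\dots\times L^2$ to $L^{2/(d-1)}(\mathbb R^d)$, with no logarithmic loss. The result covers spheres, elliptic paraboloids and all real analytic hypersurfaces that contain no line segment. In $\mathbb R^3$ it extends to the light cone and to all surfaces of nonzero Gaussian curvature. The exponent cannot be lowered.

AMS classification: 42B10, 42B20, 35Q41

## 1. Introduction and main result

Let $S_1,\dots,S_d$ be smooth embedded hypersurfaces in $\mathbb R^d$, $d\ge2$, with unit normals $\nu_j$, and let $K_j\subset S_j$ be compact. We study the extension operators
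$$E_jf(x)=\int_{K_j}e^{ix\cdot\zeta}f(\zeta)\,dS(\zeta)$$
under the transversality assumption
$$\det(\nu_1(\zeta_1),\dots,\nu_d(\zeta_d))\ne0\qquad\text{for all }\zeta_j\in K_j. \tag{1.1}$$
Bennett–Carbery–Tao [5] conjectured that (1.1) implies
$$\Big\|\prod_{j=1}^dE_jf_j\Big\|_{L^{2/(d-1)}(\mathbb R^d)}\le C\prod_{j=1}^d\|f_j\|_{L^2(K_j)}. \tag{1.2}$$

A hypersurface is of *finite type* at $\zeta$ if no line has contact of infinite order with it at $\zeta$. In terms of a local defining function $P$, this means that for every unit vector $n$ there is $k\ge1$ with $\partial_n^kP(\zeta)\neq0$. Our main result proves the conjecture for these hypersurfaces.

**Theorem 1.1.** *Assume (1.1), and let each $S_j$ be of finite type at every point of $K_j$. Then (1.2) holds.*

*Remark 1.* Hypersurfaces with definite second fundamental form are of finite type, with $k\le2$. So are real analytic hypersurfaces that contain no line segment.

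*Remark 2.* The conjecture in [5] has no type assumption. Apart from Theorem 1.2 below, we do not treat hypersurfaces of infinite type, such as cones in dimension $d\geq4$.

The case $d=2$ of (1.2) follows from Plancherel's theorem. For $d\ge3$, the estimate was proved in [5] on balls of radius $R$ with a loss of $R^\varepsilon$. Guth [14] obtained the endpoint of the related multilinear Kakeya inequality, which reduces the loss to a power of $\log R$; see Bennett [4] and Zhang [19]. Tao [17] removed the loss for all exponents larger than $2/(d-1)$. Carbery–Hänninen–Valdimarsson [11] showed that (1.2) would follow from the Mizohata–Takeuchi conjecture, but Cairo [10] disproved that conjecture. As far as we know, (1.2) has remained open for $d\geq3$ even for the sphere and the paraboloid.

For the paraboloid, Theorem 1.1 is an estimate for the Schrödinger equation. If $K_0,\dots,K_n\subset\mathbb R^n$ are compact, no affine hyperplane meets all of them, and $\operatorname{supp}\hat u_j\subset K_j$, then
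$$\Big\|\prod_{j=0}^ne^{it\Delta}u_j\Big\|_{L^{2/n}(\mathbb R^{1+n})}\le C\prod_{j=0}^n\|u_j\|_{L^2}.$$

For $d=3$, a bound without loss is known for the integral of $E_1f_1E_2f_2E_3f_3$ *without* absolute values. This is the nonlinear Loomis–Whitney inequality of Bennett–Carbery–Wright [6] and Bejenaru–Herr–Tataru [3]. It is the key estimate in the work of Bejenaru–Herr–Holmer–Tataru [2] on the 2d Zakharov system. There, interactions are sorted by their degree of transversality. The transversal ones are controlled through a lower bound on a determinant, and the nearly parallel ones are treated as a lower-dimensional problem.

We run a loosely similar dichotomy in physical space, at every point and scale. The proof rests on

1. a determinant inequality for the stress tensor of the waves, tested against Hessians of convex functions;
2. a cutoff estimate which refines the resolution of this tensor, with summable errors, wherever the tensor is non-degenerate;
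3. the observation that where the tensor degenerates, one wave nearly satisfies an additional equation. On a hypersurface of finite type this can happen only a bounded number of times.

The first ingredient and its proof by optimal transport are due to Serre [16]. Links between divergence constraints and Kakeya inequalities have been noticed before, see for instance De Philippis–Pigati [12], and we claim no novelty for them. Proposition 4.4 is a form of the induction on scales in [4, 5]. The alternative between (2) and (3) is also related to the broad–narrow analysis of Bourgain–Guth [7] and to the localized estimates of Bejenaru [1].

In three dimensions the method reaches some ruled surfaces. These include the hyperbolic paraboloid and the configuration of two paraboloids and a cone from [2].

**Theorem 1.2.** *Let $d=3$ and assume (1.1). Suppose that near each point of $K_j$, the surface $S_j$ is of finite type, or has nonzero Gaussian curvature, or is a piece of the cone $\{(\xi,\tau):|\tau|=|\xi|>0\}$. Then (1.2) holds.*

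Section 2 fixes notation. In Section 3 we reduce Theorem 1.1 to a family of estimates suited to induction. Section 4 contains the building blocks, and Section 5 combines them in a stopping time argument. In Section 6 we prove Theorem 1.2 and recall why the exponent is optimal. The determinant inequality is proved in the Appendix.

## 2. Notation and function spaces

Throughout, $p=1/(d-1)$, so that $dp-1=p$ and $d^2p-dp=d$. Implicit constants may depend on $d$ and on the hypersurfaces. We put $B_r=B(0,r)$ and $D=-i\nabla$. Real symmetric matrices are ordered as quadratic forms, and $A:H=\operatorname{tr}(AH)$.

Let $w(x)=c_d\langle x\rangle^{-2d}$ with $\int w=1$, and let $w_r=r^{-d}w(\cdot/r)$. For $1\le r\le L$,
$$|\nabla^kw_r|\lesssim r^{-k}w_r,\qquad w_r(x)\lesssim\langle (x-y)/r\rangle^{2d}w_r(y), \tag{2.1}$$
$$\mathbf 1_{B_L}*w_r\lesssim L^dw_L,\qquad w_r(x)\lesssim (r/L)^dw_L(x)\quad\text{if }|x|\ge L. \tag{2.2}$$
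Consequently, if $A$ is a nonnegative function or matrix field, then $A*w_r(x)$ changes by a bounded factor when $x$ moves by $O(r)$ or $r$ changes by a bounded factor. We call this *slow variation*.

If $g$ is Lipschitz and supported in $B(x_0,L)$, and $1\leq r\le L$, then
$$|g*w_r-g|\lesssim r\|\nabla g\|_\infty\,L^dw_L(\cdot-x_0). \tag{2.3}$$
On $B(x_0,2L)$ this holds because $w$ has a finite first moment. Outside this ball it follows from (2.2) and $\|g\|_\infty\lesssim L\|\nabla g\|_\infty$.

We use the local norms $\|F\|_{x,r}^2=(|F|^2*w_r)(x)$. Fourier multipliers satisfy
$$\|m(D)F\|_{x,r}\le C_d\sum_{|\alpha|\le d}r^{-|\alpha|}\|\partial^\alpha m\|_\infty\,\|F\|_{x,r}. \tag{2.4}$$
After translation and scaling, this is the boundedness of multiplication by $m$ on $H^{-d}$.

For $\mathbf F=(F_1,\dots,F_d)$ we define
$$\Phi(x)=\prod_{j}|F_j(x)|^{2p},\qquad \Phi_r(x)=\prod_j\|F_j\|_{x,r}^{2p}.$$
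If the Fourier supports lie in a fixed bounded set, then $F_j=F_j*\phi$ for a fixed Schwartz function $\phi$. The Cauchy–Schwarz inequality then gives
$$\Phi\lesssim\Phi_1. \tag{2.5}$$

Fix a Schwartz function $\eta$ with $\operatorname{supp}\hat\eta\subset B_1$ and $|\eta|\ge1$ on $B_2$. With $\eta_{x,L}=\eta((\cdot-x)/L)$ we have
$$\|\eta_{x,L}F\|_2^2\lesssim L^d\|F\|_{x,L}^2. \tag{2.6}$$

Finally, let $\mathcal C$ be the set of smooth convex functions $\psi$ on $\mathbb R^d$ with $|\nabla\psi|\le1$ and bounded Hessian. For a continuous field $A$ of nonnegative matrices we set
$$[A]=\sup_{\psi\in\mathcal C}\int A:\nabla^2\psi\,dx.$$
If $A\in W^{1,1}$, an integration by parts gives $[A]\le\|\operatorname{div}A\|_{L^1}$.

## 3. The reduced estimate

By compactness and the quasi-triangle inequality, it is enough to prove (1.2) for $f_j$ supported near given points $\zeta_j\in K_j$. After a linear change of variables the normal at $\zeta_j$ is $e_j$. Such a change preserves finite type.

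Choose real functions $P_j\in C_c^\infty(\mathbb R^d)$ that define $S_j$ near $\zeta_j$, with $\nabla P_j(\zeta_j)=e_j$. Let $\varepsilon_0>0$ be a small constant depending only on $d$. Since the unit sphere is compact, there are $a,c_0>0$ and $k_0\in\mathbb N$ such that, on $B(\zeta_j,2a)$, the function $P_j$ defines $S_j$ and
$$|\nabla P_j-e_j|\le\varepsilon_0, \tag{3.1}$$
$$\sum_{k=1}^{k_0}|\partial_n^kP_j|\ge c_0\quad\text{for all unit vectors }n. \tag{3.2}$$
We may assume that $f_j$ is supported in $U_j=B(\zeta_j,a)$.

Given a list $\mathbf n=(n_1,\dots,n_m)$ of unit vectors, let $\mathcal P_j(\mathbf n)$ be the family of the $2^m$ functions
$$\partial_{n_{i_1}}\cdots\partial_{n_{i_k}}P_j,\qquad 0\le k\le m,\quad i_1<\dots<i_k.$$
It contains $P_j$. Appending a vector $n$ to the list adds the functions $\partial_nq$, $q\in\mathcal P_j(\mathbf n)$. We put
$$\Sigma_j(\mathbf n,\delta)=\{\zeta:\operatorname{dist}(\zeta,U_j)\le\delta,\ |q(\zeta)|\le\delta\text{ for all }q\in\mathcal P_j(\mathbf n)\}.$$
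The following lemma is the only place where finite type is used.

**Lemma 3.1.** *There are $m_*\in\mathbb N$ and $\delta_*>0$ such that $\Sigma_j(\mathbf n,\delta)$ is empty whenever $\mathbf n$ has length $m_*$ and $\delta\le\delta_*$.*

*Proof.* Cover the unit sphere by $M$ caps of radius $\varepsilon$, and let $m_*=k_0M$. Then $k_0$ entries of $\mathbf n$ lie in one cap, with center $n$ say. For $1\le k\le k_0$, the function $\partial_n^kP_j$ differs from a member of $\mathcal P_j(\mathbf n)$ by $O(\varepsilon)$. On $\Sigma_j(\mathbf n,\delta)$, the left side of (3.2) is therefore $O(\varepsilon+\delta)$. This is impossible for small $\varepsilon$ and $\delta$. ∎

Let $\mathbf m\in\{0,\dots,m_*\}^d$. We call $\mathbf F\in L^2(\mathbb R^d)^d$ *$(\mathbf m,\delta)$-admissible* if there are lists $\mathbf n_j$ of length $m_j$ with $\operatorname{supp}\hat F_j\subset\Sigma_j(\mathbf n_j,\delta)$. Derivatives of each order of the functions in $\mathcal P_j(\mathbf n_j)$ are bounded uniformly in $\mathbf n_j$, so no constant below depends on the lists. In particular, for $L\geq1$,
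$$\mathbf F\text{ is }(\mathbf m,\delta)\text{-admissible},\ L\le\delta^{-1}\quad\Longrightarrow\quad\eta_{x,L}\mathbf F\text{ is }(\mathbf m,C/L)\text{-admissible}. \tag{3.3}$$

**Theorem 3.2.** *For every $\mathbf m\in\{0,\dots,m_*\}^d$, every $\delta>0$ and every $(\mathbf m,\delta)$-admissible $\mathbf F$,*
$$\int\Phi\,dx\lesssim\delta^{dp}\prod_j\|F_j\|_2^{2p}. \tag{3.4}$$

The case $\mathbf m=0$ implies Theorem 1.1. Indeed, the functions $F_j=\eta_{0,R}E_jf_j$ are $(0,C/R)$-admissible. Since $S_j\cap U_j$ is a graph over $e_j^\perp$, Plancherel's theorem on the hyperplanes $x_j=\text{const}$ gives $\|F_j\|_2^2\lesssim R\|f_j\|_2^2$. Thus (3.4) yields (1.2) on $B_R$, with a constant independent of $R$.

We record two simple facts. First, (3.4) holds when $\delta\gtrsim1$, since the inequalities of Hölder and Bernstein give
$$\int\Phi\le\prod_j\|F_j\|_{2dp}^{2p}\lesssim\prod_j\delta^{p}\|F_j\|_2^{2p}. \tag{3.5}$$
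Second, suppose that (3.4) holds for some $\mathbf m$. By (3.3) and (2.6), every $(\mathbf m,\delta)$-admissible $\mathbf F$ then satisfies
$$\int_{B(x,L)}\Phi\lesssim L^d\Phi_L(x),\qquad 1\le L\le\delta^{-1}. \tag{3.6}$$

## 4. Multilinear estimates

Theorem 3.2 will follow by downward induction from the next statement.

**Proposition 4.1.** *Let $m_j<m_*$ for all $j$. If (3.4) holds for each of $\mathbf m+e_1,\dots,\mathbf m+e_d$, then it holds for $\mathbf m$.*

We prove it in Section 5 and collect the necessary estimates here. The first is a version of Serre's inequality.

**Proposition 4.2** (Determinant inequality, see [16]). *Every continuous field $A$ of nonnegative matrices satisfies*
$$\int(\det A)^p\,dx\lesssim[A]^{dp}.$$

For the rest of this section $\mathbf F$ is $(\mathbf m,\delta)$-admissible, with $\delta\le a/2$. For $q\in\mathcal P_j(\mathbf n_j)$ let $V_{j,q}=(\nabla q)(D)F_j$, a function with values in $\mathbb C^d$. We define the stress tensor and two densities by
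$$A=\sum_{j,q}\operatorname{Re}\big(V_{j,q}\otimes\overline{V_{j,q}}\big),\qquad\rho=\sum_j|F_j|^2,\qquad\tau=\sum_{j,q}|q(D)F_j|^2.$$
Their convolutions with $w_r$ are denoted by $A_r,\rho_r,\tau_r$. For $n\in\mathbb R^d$,
$$n\cdot A_r(x)n=\sum_{j,q}\|(\partial_nq)(D)F_j\|_{x,r}^2. \tag{4.1}$$
In particular $A_r\ge0$.

**Proposition 4.3** (The stress tensor). *For $r\ge1$ we have $\operatorname{tr}A_r\lesssim\rho_r$ and*
$$|\operatorname{div}A_r|\lesssim r^{-2}\rho_r+(\rho_r\tau_r)^{1/2}, \tag{4.2}$$
$$\Phi_r\lesssim(\det A_r)^p. \tag{4.3}$$

*Proof.* The bound on the trace follows from (2.4).

To prove (4.2), fix $x,j,q$, and write $F=F_j$, $V=V_{j,q}$ and $b(y)=w_r(x-y)$. Taylor's formula gives
$$[q(D),b]F=-i\nabla b\cdot V+\mathcal RF,$$
where $\mathcal R$ has the kernel
$$\check q(y-y')\big(b(y')-b(y)-\nabla b(y)\cdot(y'-y)\big).$$
Since $\check q$ is a Schwartz function, (2.1) bounds this kernel by
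$$Cr^{-2}\langle y-y'\rangle^{-d-1}b(y)^{1/2}b(y')^{1/2}.$$
We pair the identity with the component $V_k$ in $L^2$. As $q$ is real,
$$-i\int(\nabla b\cdot V)\overline{V_k}=\langle bF,q(D)V_k\rangle-\langle b\,q(D)F,V_k\rangle-\langle\mathcal RF,V_k\rangle.$$
We have $q(D)V_k=(\partial_kq)(D)q(D)F$. By (2.4), the first two terms on the right are $O(\|F\|_{x,r}\|q(D)F\|_{x,r})$. By Young's inequality, the third is $O(r^{-2}\|F\|_{x,r}^2)$. Finally, $-\operatorname{Re}\int(\nabla b\cdot V)\overline{V_k}$ is the contribution of $(j,q)$ to the $k$-th component of $\operatorname{div}A_r(x)$. This proves (4.2).

For (4.3) we may assume that $r$ is large, by slow variation, and that no $F_j$ vanishes identically. Let $V=V_{j,P_j}$ and
$$u_j=\|F_j\|_{x,r}^{-1}\operatorname{Re}\int b\,V\overline{F_j}\in\mathbb R^d.$$
The Cauchy–Schwarz inequality gives $(n\cdot u_j)^2\le\|n\cdot V\|_{x,r}^2$. Hence $A_r(x)\ge\sum_ju_j\otimes u_j$.

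Choose a smooth $\varphi_j$ with $0\le\varphi_j\le1$, supported in $B(\zeta_j,2a)$ and equal to $1$ on $B(\zeta_j,3a/2)$. Then $V-e_jF_j=\big(\varphi_j(\nabla P_j-e_j)\big)(D)F_j$. By (2.4) and (3.1),
$$\Big|\frac{u_j}{\|F_j\|_{x,r}}-e_j\Big|\le C_d'\varepsilon_0+\frac Cr\le\frac1{2d}.$$
It follows that $\det A_r(x)\ge\det(u_1,\dots,u_d)^2\gtrsim\prod_j\|F_j\|_{x,r}^2$. ∎

If $\|F_j\|_2=1$ for all $j$, Plancherel's theorem gives $\int\tau_r\lesssim\delta^2$. Then (4.2) yields
$$[A_r]\lesssim r^{-2}+\delta. \tag{4.4}$$
By (4.3), Proposition 4.2 and homogeneity in each $F_j$, we obtain in general
$$\int\Phi_r\lesssim(r^{-2}+\delta)^{dp}\prod_j\|F_j\|_2^{2p}. \tag{4.5}$$

This allows us to pass from the scale $r$ to the scale $r^2$ at the cost of a constant.

**Proposition 4.4** (Change of scale). *There is $\kappa>0$ such that, for $1\le r\le L\le\delta^{-1}$,*
$$\int_{B(x,L)}\Phi_r\lesssim\Big(\frac{\log 2L}{\log2r}\Big)^\kappa L^d\Phi_L(x),\qquad\int_{B(x,L)}\Phi\lesssim(\log2L)^\kappa L^d\Phi_L(x). \tag{4.6}$$

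*Proof.* By (2.5) it suffices to prove the first bound. By slow variation we may assume that $r$ is large.

Suppose first that $L\le r^2$, and let $\tilde F_j=\eta_{x,L}F_j$. We split the convolution with $w_r$ into the parts inside and outside $B(x,2L)$. By (2.2),
$$\|F_j\|_{y,r}^2\lesssim\|\tilde F_j\|_{y,r}^2+\|F_j\|_{x,L}^2,\qquad y\in B(x,L).$$
We raise this to the power $p\le1$ and expand the product over $j$.

The term containing all $d$ functions $\tilde F_j$ has integral $O(L^d\Phi_L(x))$, by (3.3), (4.5) and (2.6). Every other term has at most $d-1=1/p$ nonconstant factors. It obeys the same bound by Hölder's inequality, because
$$\int\|\tilde F_j\|_{y,r}^2\,dy=\|\tilde F_j\|_2^2\lesssim L^d\|F_j\|_{x,L}^2.$$

For general $L$ we use the following consequence of Fubini's theorem. If $\Psi\geq0$ and $s\le L$, then
$$\int_{B(x,L)}\Psi\lesssim\int_{B(x,2L)}\Big(s^{-d}\int_{B(y,s)}\Psi\Big)dy. \tag{4.7}$$
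The ball $B(x,2L)$ is covered by boundedly many balls of radius $L$. We can therefore iterate the first case along the scales $r,r^2,r^4,\dots,L$, losing a fixed constant at each step. There are $O(1)+\log_2(\log2L/\log2r)$ steps, which gives (4.6). ∎

The logarithm in (4.6) is the loss that we have to remove. We call a point $x$ *non-degenerate at scale $L$* if
$$A_L(x)\ge L^{-1/10}\rho_L(x)\,I,$$
and *degenerate at scale $L$* otherwise. Near non-degenerate points, the resolution can be refined with a small error.

**Proposition 4.5** (Non-degenerate interactions). *Assume that $\|F_j\|_2=1$ for all $j$. Let $1\le L\le\delta^{-5/8}$, $r'=L^{4/5}$ and $r=L^{16/25}$. Let $G$ be a set of points that are non-degenerate at scale $L$. Let $\chi$ be smooth and supported in $G+B_{3L}$, with $|\nabla^k\chi|\lesssim L^{-k}$ for $0\le k\le3$. Then, for all $\psi\in\mathcal C$,*
$$\Big|\int\chi\,(A_r-A_{r'}):\nabla^2\psi\Big|\lesssim L^{-1/10}\Big(\delta+\int_{G+B_{6L}}A_L:\nabla^2\psi\Big). \tag{4.8}$$

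*Proof.* Using a partition of unity, write $\chi=\sum_i\chi^i$. Here $\chi^i$ is supported in $B(x_i,L)$ and satisfies the same derivative bounds as $\chi$. The centers lie in $G+B_{4L}$, and the balls $B(x_i,2L)$ have bounded overlap.

Fix $i$ and put
$$h=L^{-d}\int_{B(x_i,2L)}\Delta\psi.$$
The divergence theorem gives $Lh\lesssim1$. By convexity, $|\nabla^2\psi|\le\Delta\psi$. Hence, by Poincaré's inequality, we can subtract an affine function from $\psi$ so that the difference $\tilde\psi$ satisfies $L^{-d}\int_{B(x_i,2L)}|\tilde\psi|\lesssim L^2h$.

For a convex function $u$ on $B_2$, one has $\sup_{B_1}(|u|+|\nabla u|)\lesssim\int_{B_2}|u|$; see [13, Section 6.3]. Therefore
$$|\tilde\psi|+L|\nabla\tilde\psi|\lesssim L^2h\quad\text{on }B(x_i,L). \tag{4.9}$$

Define
$$X=\chi^i\nabla\tilde\psi-\tilde\psi\nabla\chi^i,\qquad g=\tilde\psi\,\nabla^2\chi^i.$$
Both are supported in $B(x_i,L)$. By (4.9), $|X|\lesssim Lh$ and $|\nabla g|\lesssim h/L$. The matrix $\nabla X+g-\chi^i\nabla^2\psi$ is antisymmetric, so
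$$\int\chi^i(A_r-A_{r'}):\nabla^2\psi=-\int X\cdot\operatorname{div}(A_r-A_{r'})+\int(g*w_r-g*w_{r'}):A. \tag{4.10}$$

By (2.3) and the trace bound, the last integral is
$$O\big((r'/L)\,hL^d\rho_L(x_i)\big),\qquad r'/L=L^{-1/5}.$$
For the first integral on the right of (4.10), let $s\in\{r,r'\}$. From (4.2) we get
$$|\operatorname{div}A_s|\lesssim(r^{-2}+L^{1/5}\delta)\rho_s+L^{-1/5}\delta^{-1}\tau_s.$$
By (2.2), $\int_{B(x_i,L)}\rho_s\lesssim L^d\rho_L(x_i)$. Moreover $Lr^{-2}=L^{-7/25}$ and $L^{6/5}\delta\le L^{-2/5}$. Using $Lh\lesssim1$ in the term with $\tau_s$, we conclude that (4.10) is bounded by a constant times
$$L^{-1/5}\Big(hL^d\rho_L(x_i)+\delta^{-1}\int_{B(x_i,L)}(\tau_r+\tau_{r'})\Big). \tag{4.11}$$

The point $x_i$ lies within distance $4L$ of a non-degenerate point. By slow variation, $A_L\gtrsim L^{-1/10}\rho_L(x_i)I$ on $B(x_i,2L)$. Since $\nabla^2\psi\geq0$, this implies
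$$hL^d\rho_L(x_i)\lesssim L^{1/10}\int_{B(x_i,2L)}A_L:\nabla^2\psi.$$
We insert this in (4.11), sum over $i$, and use $\int\tau_s\lesssim\delta^2$. ∎

At degenerate points we use the induction hypothesis.

**Proposition 4.6** (Degenerate interactions). *Assume the hypotheses of Proposition 4.1. Let $1\le s\le L\le\delta^{-1}$, and let $x$ be degenerate at scale $L$. Then, for every $s$-separated set $Y\subset B(x,L)$,*
$$\sum_{y\in Y}\int_{B(y,s)}\Phi\lesssim\sum_{y\in Y}s^d\Phi_s(y)+L^{d-p/30}\Phi_L(x). \tag{4.12}$$

*Proof.* Choose $j$ for which $\|F_j\|_{x,L}$ is largest. By (4.1), there is a unit vector $n$ such that
$$\sum_{q\in\mathcal P_j(\mathbf n_j)}\|(\partial_nq)(D)F_j\|_{x,L}^2\le d\,L^{-1/10}\|F_j\|_{x,L}^2. \tag{4.13}$$
Let $\sigma=L^{-1/40}$, and let $Q=(\partial_nq)_q$, a map into $\mathbb R^{2^{m_j}}$. Let $\beta$ be smooth, with $\beta(t)=1$ for $|t|\le1/2$ and $\beta(t)=0$ for $|t|\ge1$. We split
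$$F_j=F_j'+F_j'',\qquad F_j'=\beta(Q/\sigma)(D)F_j.$$
Let $\mathbf F'$ and $\mathbf F''$ be the tuples obtained by replacing $F_j$ with $F_j'$ and $F_j''$. We denote the corresponding products by $\Phi'$ and $\Phi''$. Both tuples are $(\mathbf m,\delta)$-admissible, and
$$\Phi\lesssim\Phi'+\Phi'',\qquad\Phi_s'\lesssim\Phi_s+\Phi_s''. \tag{4.14}$$

*The part $\mathbf F'$.* Since $\delta\le\sigma$, this tuple is also $(\mathbf m+e_j,\sigma)$-admissible, with $n$ appended to $\mathbf n_j$. Let $s_1=\min\{s,\sigma^{-1}\}$. The induction hypothesis, in the form (3.6), gives
$$\int_{B(z,s_1)}\Phi'\lesssim s_1^d\Phi'_{s_1}(z)\quad\text{for all }z.$$
We have $s\le s_1^{40}$, so the passage from $s_1$ to $s$ in (4.6) costs only a constant. With (4.7) we obtain
$$\int_{B(y,s)}\Phi'\lesssim s^d\Phi_s'(y). \tag{4.15}$$

*The part $\mathbf F''$.* The functions $\gamma_q(t)=(1-\beta(t))t_q/|t|^2$ are bounded with all their derivatives, and
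$$F_j''=\sigma^{-1}\sum_q\gamma_q(Q/\sigma)(D)\,(\partial_nq)(D)F_j.$$
The derivatives of order $\alpha$ of $\gamma_q(Q/\sigma)$ are $O(\sigma^{-|\alpha|})$, and $\sigma^{-1}\le L$. Thus (2.4) and (4.13) give $\|F_j''\|_{x,L}^2\lesssim L^{-1/20}\|F_j\|_{x,L}^2$. Hence
$$\Phi_L''(x)\lesssim L^{-p/20}\Phi_L(x). \tag{4.16}$$

Now (4.14), (4.15) and the second bound in (4.6) yield
$$\int_{B(y,s)}\Phi\lesssim s^d\Phi_s(y)+(\log2L)^\kappa s^d\Phi_s''(y).$$
By slow variation and the first bound in (4.6),
$$\sum_{y\in Y}s^d\Phi_s''(y)\lesssim\int_{B(x,2L)}\Phi_s''\lesssim(\log2L)^\kappa L^d\Phi_L''(x).$$
Together with (4.16), this proves (4.12). ∎

## 5. The stopping time and the proof of Theorem 1.1

*Proof of Proposition 4.1.* We normalize $\|F_j\|_2=1$. Let $R_0$ be a large constant. By (3.5) we may assume that $\delta\le\min\{a/2,R_0^{-4}\}$.

*Step 1: scales and cutoffs.* Choose $N\geq1$ and scales $r_0<\dots<r_{N+2}$ with
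$$r_{k+1}=r_k^{5/4},\qquad r_N=\delta^{-1/2},\qquad R_0\le r_0<R_0^{5/4}.$$
Then $r_{N+1}=\delta^{-5/8}$, and $r_{k+1}/r_k\ge R_0^{1/4}$ is large.

For $2\le l\le N+1$, let $G_l$ be the set of points that are non-degenerate at all of the scales $r_l,\dots,r_{N+1}$. Put $G_{N+2}=\mathbb R^d$. These sets increase with $l$.

Mollifying the indicator function of $G_l+B_{2r_l}$ at scale $r_l$ gives a smooth function $0\le\chi_l\le1$ with
$$\chi_l=1\text{ on }G_l+B_{r_l},\qquad\operatorname{supp}\chi_l\subset G_l+B_{3r_l},\qquad|\nabla^k\chi_l|\lesssim r_l^{-k}.$$
We also set $\chi_1=0$ and $\chi_{N+2}=1$. Then
$$\chi_{l+1}=1\quad\text{on }\operatorname{supp}\chi_l. \tag{5.1}$$

*Step 2: tensors of variable resolution.* Let $T_{N+1}=A_{r_{N+1}}$ and $T_N=A_{r_N}$. For $0\le k\le N-1$, define
$$T_k=T_{k+1}+\chi_{k+2}(A_{r_k}-A_{r_{k+1}}).$$
Summation by parts gives
$$T_k=\chi_{k+2}A_{r_k}+\sum_{i=k+1}^N(\chi_{i+2}-\chi_{i+1})A_{r_i}. \tag{5.2}$$
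By (5.1), the coefficients are nonnegative, so $T_k\ge0$. Moreover,
$$T_l=A_{r_l}\quad\text{on }G_{l+1}+B_{r_{l+1}},\qquad 2\le l\le N+1. \tag{5.3}$$

We apply Proposition 4.5 with $L=r_{k+2}$, $G=G_{k+2}$ and $\chi=\chi_{k+2}$. By (5.3), $A_L=T_{k+2}$ on $G+B_{6L}$. Hence
$$[T_k]\le[T_{k+1}]+Cr_{k+2}^{-1/10}\big(\delta+[T_{k+2}]\big).$$
The quantities $t_k=\delta+\max_{l\ge k}[T_l]$ therefore satisfy
$$t_k\le(1+Cr_{k+2}^{-1/10})\,t_{k+1}.$$
By (4.4), $t_N\lesssim\delta$. The sum $\sum_kr_k^{-1/10}$ is bounded independently of $N$, so $[T_k]\lesssim\delta$ for all $k$. Proposition 4.2 now gives
$$\int(\det T_k)^p\lesssim\delta^{dp},\qquad0\le k\le N+1. \tag{5.4}$$

*Step 3: two consequences of (5.4).* The sets
$$Z_k=\{\chi_{k+2}\ge1/2>\chi_{k+1}\},\qquad0\le k\le N,$$
partition $\mathbb R^d$. The coefficient of $A_{r_k}$ in $T_0$ is $c_k=\chi_{k+2}-\chi_{k+1}$, and $\sum_kc_k=1$.

By (5.1), $c_k\ge1/2$ on $Z_k$. Since $|\nabla c_k|\lesssim r_{k+1}^{-1}$, we have $c_k\ge1/4$ on $Z_k+B_{r_k}$ if $R_0$ is large. Thus $T_0\ge A_{r_k}/4$ on this set, and each point belongs to at most four such sets. From (4.3) and (5.4) we obtain
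$$\sum_{k=0}^N\int_{Z_k+B_{r_k}}\Phi_{r_k}\lesssim\delta^{dp}. \tag{5.5}$$

Next, let $\Omega_l=G_{l+1}\setminus G_l$ for $2\le l\le N+1$. Every point of $\Omega_l$ is degenerate at scale $r_l$. By (5.3), (4.3) and (5.4),
$$\int_{\Omega_l+B_{r_l}}\Phi_{r_l}\lesssim\delta^{dp}\quad\text{for each }l. \tag{5.6}$$

*Step 4: summation.* Since $r_0\sim1$, (2.5) and (5.5) give $\int_{Z_0}\Phi\lesssim\delta^{dp}$.

For $k\ge1$, let $Y_k$ be a maximal $r_k$-separated subset of $Z_k$. Let $W_l$ be a maximal $r_l$-separated subset of $\Omega_l$. A point $y\in Y_k$ satisfies $\chi_{k+1}(y)<1$, so it does not belong to $G_{k+1}$. Hence $y\in\Omega_l$ for some $l$ with $k+1\le l\le N+1$. We assign $y$ to one point $x\in W_l$ with $y\in B(x,r_l)$.

For each triple $(k,l,x)$, we apply Proposition 4.6 with $s=r_k$ and $L=r_l$ to the points of $Y_k$ assigned to $x$. For a given $l$ there are fewer than $l$ values of $k$. The balls $B(y,r_k)$, $y\in Y_k$, cover $Z_k$, so
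$$\sum_{k=1}^N\int_{Z_k}\Phi\lesssim\sum_{k=1}^N\sum_{y\in Y_k}r_k^d\Phi_{r_k}(y)+\sum_{l=2}^{N+1}l\,r_l^{-p/30}\sum_{x\in W_l}r_l^d\Phi_{r_l}(x).$$
By slow variation and (5.5), the first double sum is $O(\delta^{dp})$. Likewise, by (5.6), each sum over $W_l$ is $O(\delta^{dp})$. Finally, $\sum_ll\,r_l^{-p/30}\lesssim1$ because $r_l\ge R_0^{(5/4)^l}$. This proves (3.4) for $\mathbf m$. ∎

*Proof of Theorems 3.2 and 1.1.* Suppose that $m_j=m_*$ for some $j$. If $\delta\le\delta_*$, then $F_j=0$ by Lemma 3.1. If $\delta>\delta_*$, then (3.5) applies. So (3.4) holds for these $\mathbf m$.

All other cases follow from Proposition 4.1, by downward induction on $m_1+\dots+m_d$. The induction has at most $dm_*$ steps, and this number does not depend on $\delta$. This proves Theorem 3.2. Theorem 1.1 was deduced from it in Section 3. ∎

## 6. Ruled surfaces and counterexamples

*Proof of Theorem 1.2.* We localize as in Section 3. Call an index $j$ *exceptional* if $S_j$ is not of finite type at $\zeta_j$. For these indices we drop (3.2) and allow only $m_j\le1$. In the case of a cone, we take $P_j$ to be a quadratic form on $B(\zeta_j,2a)$.

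The induction step does not use (3.2). It therefore suffices to prove (3.4), for small $\delta$, when $m_j=1$ for some exceptional $j$.

We claim that $\Sigma_j((n),\delta)$ lies within distance $C\delta^{1/2}$ of a bounded number of arcs in $S_j\cap B(\zeta_j,2a)$, with bounded length and curvature.

Suppose first that the Gaussian curvature is nonzero. Then $\nabla^2P_j\,n$ is not parallel to $\nabla P_j$ for any unit tangent vector $n$. By compactness, $|\nabla P_j\wedge\nabla\partial_nP_j|\gtrsim1$ on $\Sigma_j((n),\delta)$ for small $\delta$. The claim follows from the implicit function theorem.

For the cone, $\partial_nP_j$ is a linear form of norm comparable to $1$. On a circular section of the cone it equals $\alpha_1\cos\theta+\alpha_2\sin\theta+\alpha_3$, with $|\alpha|\sim1$. This function is $O(\delta)$ only within two arcs of length $O(\delta^{1/2})$. Two segments of generators therefore suffice, and the claim is proved.

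Let $s=\delta^{-1/2}$ and $\tilde F_i=\eta_{z,s}F_i$. We split $\tilde F_j$ into boundedly many pieces, each with Fourier support within $C/s$ of a short arc $\Gamma$. The unit tangent $t$ of $\Gamma$ satisfies $|t\cdot e_j|\le\varepsilon_0$. If $\Gamma$ is short enough, there is $i\ne j$ with $|t\cdot e_i|\ge1/2$ along $\Gamma$.

By (3.1), $P_i$ then has derivative of size at least $1/4$ along every translate of $-\Gamma$ that meets $B(\zeta_i,3a/2)$. Hence, uniformly in $\zeta$,
$$\big|(\Gamma+B_{C/s})\cap(\zeta-\Sigma_i(\emptyset,C/s))\big|\lesssim s^{-3}.$$
By Plancherel's theorem and the Cauchy–Schwarz inequality, the product of this piece with $\tilde F_i$ has $L^2$ norm $O(s^{-3/2}\|\tilde F_j\|_2\|\tilde F_i\|_2)$. We place the third function in $L^2$ and use (2.6). This gives
$$\int_{B(z,s)}\Phi\lesssim s^3\Phi_s(z).$$
Integrating in $z$ and applying (4.5), we obtain
$$\int\Phi\lesssim\int\Phi_s\lesssim\delta^{3/2}\prod_i\|F_i\|_2,$$
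which is (3.4). ∎

We close with the standard example, see [5], which shows that the exponent in (1.2) is optimal. Suppose that each $K_j$ has nonempty interior in $S_j$. Let $f_j$ be the indicator function of a cap of radius $\varepsilon$ in $K_j$. Then $|E_jf_j|\gtrsim\varepsilon^{d-1}$ on $B_{c/\varepsilon}$, so
$$\frac{\|\prod_jE_jf_j\|_{L^q}}{\prod_j\|f_j\|_2}\gtrsim\varepsilon^{\frac{d(d-1)}2-\frac dq}.$$
The right side is unbounded as $\varepsilon\to0$ whenever $q<2/(d-1)$.

## Appendix A. Proof of Proposition 4.2

We follow Serre [16], and use the following theorem of Brenier [8] and McCann [15]; see also [18, Theorems 2.12 and 4.8].

*Let $f$ be a compactly supported probability density on $\mathbb R^d$. There is a convex function $\psi$ whose gradient maps $f\,dx$ to the normalized Lebesgue measure on $B_1$. For any such $\psi$, the density $H$ of the absolutely continuous part of $\nabla^2\psi$ satisfies $\det H=|B_1|f$ almost everywhere on $\{f>0\}$.*

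We may take $\psi$ to be $1$-Lipschitz on $\mathbb R^d$. To arrange this, replace it by the supremum of its supporting affine functions with slope in $\overline{B_1}$. This does not change its gradient almost everywhere on $\{f>0\}$.

Let $g=\mathbf 1_{B_R}(\det A)^p$ and $J=\int g$. We may assume that $J>0$, and we apply the theorem to $f=g/J$.

For a standard mollifier $\phi_\varepsilon$ we have $\psi*\phi_\varepsilon\in\mathcal C$ and $\nabla^2(\psi*\phi_\varepsilon)\ge H*\phi_\varepsilon$. Since $H*\phi_\varepsilon\to H$ almost everywhere, Fatou's lemma gives $\int A:H\le[A]$.

On $\{g>0\}$ we have $\det A=g^{d-1}$. The inequality between the arithmetic and geometric means yields, almost everywhere on this set,
$$A:H\ge d\,(\det A\det H)^{1/d}=d\,|B_1|^{1/d}J^{-1/d}g.$$
Integrating, we find $J^{(d-1)/d}\lesssim[A]$, that is, $J\lesssim[A]^{dp}$. Letting $R\to\infty$ completes the proof. ∎
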